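\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,bm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bW}{\mathbf W}
\newcommand{\mass}{\mathbf M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\bw}{\mathbf w}
\newcommand{\p}{\mathbf p}
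\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\gB}{\mathfrak B}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Dir}{\operatorname{Dir}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathop{\hbox{\vrule height 7pt width .3pt depth 0pt
\vrule height .3pt width 5pt depth 0pt}}\nolimits}

\title[Isolated singularities under optimal assumptions]
{Regularity of $2$-dimensional area minimizing and semicalibrated currents under optimal assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $2$-dimensional integral current has a discrete interior singular set if it minimizes area in a $C^{1,1}$ submanifold or for a $C^{1,1}$ metric, or if it is semicalibrated by a Lipschitz form. This was known for $C^{3,\eps}$ submanifolds and $C^{2,\eps}$ forms. In each case the statement fails in every lower H\"older class. The proof uses no center manifold.
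\end{abstract}

\maketitle

Chang \cite{Ch}, relying on Almgren's theory \cite{Alm}, showed that the interior singularities of a $2$-dimensional area minimizing current are isolated. De Lellis, Spadaro and Spolaor \cite{DSS1,DSS2,DSS3,DSS4} gave a complete proof and extended the result to semicalibrated currents and to cross sections of $3$-dimensional minimizing cones. Their theorem includes those of Rivi\`ere and Tian \cite{RT} on pseudoholomorphic cycles and of Bellettini and Rivi\`ere \cite{BR} on special Legendrian cycles.

The currents of \cite{DSS3} are defined in $C^2$ submanifolds and for $C^1$ forms, but \cite[Theorem 0.2]{DSS3} requires the classes $C^{3,\eps}$ and $C^{2,\eps}$. As far as we know, discreteness has not been proved under weaker hypotheses. The closest result is due to Nardulli and Resende \cite{NR}, who obtain Almgren's bound $m-2$ on the Hausdorff dimension of the singular set of an $m$-dimensional minimizer in $C^{2,\gamma}$ submanifolds and metrics, and leave open the case of $C^2$ metrics. For $m=2$ their bound does not give discreteness. The recent work of Krummel and Wickramasekera \cite{KW}, which describes branch points in all dimensions and reduces the role of the center manifold, is set in euclidean space. In this note we find the exact threshold for surfaces.

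\begin{definition}\label{d:classes}
Let $\Sigma$ be a $C^1$ submanifold of a euclidean space, or a smooth manifold with a continuous Riemannian metric, and let $T$ be a $2$-dimensional integral current in $\Sigma$.
\begin{itemize}
\item[(a)] $T$ is \emph{area minimizing} if no current $T+\partial R$, with $R$ integral and compactly supported in $\Sigma$, has smaller mass.
\item[(b)] $T$ is \emph{semicalibrated} by a continuous $2$-form $\omega$ if the comass of $\omega$ is everywhere at most $1$ and $\omega(\vec T)=1$ holds $\|T\|$-a.e.
\end{itemize}
The set $\Sing(T)$ consists of the points of $\spt T\setminus\spt\partial T$ near which $T$ is not a constant multiple of an embedded $C^1$ surface.
\end{definition}

\begin{theorem}\label{t:main}
Assume one of the following.
\begin{itemize}
\item[(a)] $T$ is area minimizing, and $\Sigma$ is a $C^{1,1}$ submanifold or has a $C^{1,1}$ metric.
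\item[(b)] $T$ is semicalibrated by a Lipschitz form, and $\Sigma$ is a $C^{1,1}$ submanifold or has a Lipschitz metric.
\end{itemize}
Then $\Sing(T)$ is discrete. More precisely, near any $z\in\spt T\setminus\spt\partial T$ the current is a finite sum $\sum_jQ_j\cur{D_j}$, where the $D_j$ are topological disks containing $z$ and the $D_j\setminus\{z\}$ are pairwise disjoint embedded $C^1$ surfaces.
\end{theorem}

\begin{theorem}\label{t:sharp}
For every $\gamma<1$ there is a $2$-dimensional current whose singular set is a segment, in each of the following classes: area minimizing in a $C^{1,\gamma}$ hypersurface of $\R^4$; area minimizing for a $C^{1,\gamma}$ metric on $\R^3$; semicalibrated by a $C^{0,\gamma}$ form in the euclidean $\R^3$.
\end{theorem}

In particular, the additional smoothness assumed in \cite[Theorem 0.2]{DSS3} is unnecessary for discreteness. (That theorem puts no such condition on cross sections of cones, and we do not discuss them.) A Lipschitz almost complex structure admits a Lipschitz Hermitian metric, so Wirtinger's inequality gives the following extension of \cite{RT}.

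\begin{corollary}
If $J$ is a Lipschitz almost complex structure, every integral $2$-cycle whose tangent planes are positively oriented $J$-complex lines has a discrete singular set.
\end{corollary}

Parametrized curves in such structures were studied by Ivashkovich and Shevchishin \cite{IS}. They need not be $C^2$, which is why we define regular points by means of $C^1$ surfaces; see also Remark \ref{r:C2}. In case (a) the proof only needs the first derivatives of the metric to be log-Lipschitz. We do not determine the critical modulus of continuity, and we claim nothing about currents of higher dimension.

Instead of approximating the average of the sheets by a smooth center manifold, we keep the rough average fixed and vary only the differences of the sheets. We show that these almost minimize a Dirichlet energy, with errors controlled by the differences themselves. If they vanish to finite order, the current splits into pieces of lower multiplicity. If they vanish to infinite order, a Carleman estimate shows that they are zero.

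Several ideas come from earlier work. The induction on branched covers is the scheme of \cite{Ch,DSS3}. Section \ref{s:excess} adapts the Gehring-type argument of \cite{DS3} and the principle of splitting before tilting of \cite{Ri,DS4}. Section \ref{s:finite} uses an epiperimetric inequality in the manner of \cite{Wh,Ch,We}. Convex Carleman weights are classical. For stationary multiple valued maps Carleman estimates were proved by Halavati and Spolaor \cite{HS}, and unique continuation for minimizing currents was studied by Brena and Decio \cite{BD}. The examples of Theorem \ref{t:sharp} rest on the branching of geodesics in $C^{1,\gamma}$ metrics, which goes back to Hartman and Wintner \cite{HW}. From \cite{DSS1,DSS2,DSS3,DSS4} we use only the uniqueness of tangent cones.

\section{Preliminaries and the induction statement}

\subsection{Notation and main assumption}
Points of $\R^{2+n}$ are written $(x,y)\in\R^2\times\R^n$, with $\p(x,y)=x$ and $\vec\pi_0=e_1\wedge e_2$. We denote by $\bB_r$ the balls of $\R^{2+n}$, by $B_r$ the disks of $\R^2$, and $\bC_r=B_r\times\R^n$. For currents we follow \cite{Sim}. If $U$ is a subset of the base, $S\res U$ means $S\res(U\times\R^n)$, the part of $S$ \emph{over} $U$. Norms and masses without subscript are euclidean. \emph{Log-Lipschitz} refers to the modulus of continuity $Cs|\log s|$.

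For $Q$-valued maps $u=\sum_i\cur{u_i}$, the metric $\cG$ on $\cA_Q$ and the graphs $\bG_u$ we follow \cite{DS1,DS2}. We write $u=\bar u+v$, where $\bar u=Q^{-1}\sum_iu_i$ and $v=\sum_i\cur{u_i-\bar u}$ is the \emph{average-free part}. Thus $|Du|^2=Q|D\bar u|^2+|Dv|^2$. We use these facts.
\begin{itemize}
\item If $u$ is Lipschitz, $\partial\bG_u$ is the graph of the trace of $u$ \cite[Theorem 2.1]{DS2}.
\item A Lipschitz $Q$-valued map on a circle decomposes into single valued Lipschitz curves, each defined on a cover of degree at most $Q$ \cite[Proposition 1.5]{DS1}.
\item There are a bi-Lipschitz embedding $\bm\xi$ of $\cA_Q$ in a euclidean space and a Lipschitz retraction $\bm\rho$ onto its image \cite[Theorem 2.1]{DS1}. Given a partition of unity $\chi_j$, we call $\bm\xi^{-1}\bm\rho(\sum_j\chi_j\bm\xi(u_j))$ the \emph{interpolation} of the maps $u_j$.
\end{itemize}

The next lemma is proved in Appendix \ref{a:coordinates}.

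\begin{lemma}\label{l:coordinates}
A $C^{1,1}$ submanifold is covered by $C^1$ charts in which the metric has log-Lipschitz first derivatives.
\end{lemma}

Since Theorem \ref{t:main} is local, we may work under the following hypothesis.

\begin{assumption}\label{a:main}
The metric $g$ and the $2$-form $\omega$ are Lipschitz in a ball of $\R^{2+n}$ centered at $0$, and $g(0)$ is euclidean. The current $T$ has no boundary in this ball, $0\in\spt T$, and either
\begin{itemize}
\item[(a)] $\omega=0$, $Dg$ is log-Lipschitz and $T$ is area minimizing for $g$; or
\item[(b)] $T$ is semicalibrated by $\omega$ with respect to $g$.
\end{itemize}
\end{assumption}

Set $\cF(S):=\mass_g(S)-S(\omega)$. This functional is subadditive, and additive over disjoint sets. Hence, in both cases, if $S$ is the restriction of $T$ to a Borel set and $S'-S$ is an integral cycle compactly supported in the ball, then
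\begin{equation}\label{e:min}
\cF(S)\le\cF(S').
\end{equation}
If $S-S'$ is supported in a convex set of diameter $r$, we can fill it by a cone or by the isoperimetric inequality. For Lipschitz $2$-forms $\varpi$ this gives
\begin{equation}\label{e:stokes}
|(S-S')(\varpi)|\le C\Lip(\varpi)\min\{r\,\mass(S-S'),\ \mass(S-S')^{3/2}\}.
\end{equation}
The \emph{excess} of a rectifiable current is
\[
\be(S):=\mass(S)-S(dx_1\wedge dx_2)=\tfrac12\int|\vec S-\vec\pi_0|^2\,d\|S\|.
\]

\subsection{Clusters}
Let $\gB_k$ be the connected $k$-fold cover of a small punctured disk $B_R\setminus\{0\}$, with its flat metric and geodesic distance $d$. We will decrease $R$ whenever convenient. We use the coordinates
\[
x=e^{-t+i\theta},\qquad \theta\in\R/2\pi k\Z,
\]
and write $D$ for the gradient in $x$ and $\nabla=(\partial_t,\partial_\theta)$. Disks $B_r(x)\subset\gB_k$ with $r\le|x|/2$ are identified with planar disks. We lift $g$, $\omega$ and $\cF$ to the cover.

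\begin{definition}\label{d:cluster}
Let $0<\kappa<\frac17$. A \emph{cluster of multiplicity $Q\ge1$} is a locally integral cycle $S$ in $\gB_k\times\R^n$ such that:
\begin{itemize}
\item[(C1)] the covering map is injective on $\spt S$ and takes $S$ to the restriction of $T$ to a Borel set;
\item[(C2)] $\p_\sharp S=Q\cur{\gB_k}$;
\item[(C3)] $|y|\le|x|^{1+7\kappa}$ on $\spt S$, and $\be(S\res B_{|x|/2}(x))\le|x|^{2+7\kappa}$ for small $|x|$.
\end{itemize}
\end{definition}

The covering map does not increase $\cF$, so by (C1) a cluster satisfies \eqref{e:min} on the cover. By \eqref{e:min} and \eqref{e:stokes}, its mass in a small ball is at most $C$ times that of any competitor. The usual comparison with the isoperimetric filling then gives
\begin{equation}\label{e:density}
\|S\|(\bB_r(x,y))\ge cr^2\qquad\text{for }(x,y)\in\spt S,\ r\le|x|/2 .
\end{equation}
The next lemma is deduced from \cite{DSS1} in Appendix \ref{a:first}.

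\begin{lemma}\label{l:first}
Near $0$, the current $T$ is a finite sum of currents whose supports meet only at $0$. After an orthogonal change of coordinates, each of them is a cluster with $k=1$, for some $\kappa>0$.
\end{lemma}

\subsection{The inductive statement}

\begin{theorem}\label{t:induction}
Let $S$ be a cluster of multiplicity $Q$ over $\gB_k$. After decreasing $R$,
\begin{itemize}
\item[(a)] either $S$ is $Q$ times the graph of a single valued $C^1$ map on $\gB_k$;
\item[(b)] or $S$ is a finite sum of currents with disjoint supports, each of which is the image of a cluster of multiplicity less than $Q$ over some $\gB_{kl}$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{t:main}}
Apply Theorem \ref{t:induction} to the clusters of Lemma \ref{l:first}, then to those produced by alternative (b), and so on. Multiplicities decrease, so the process ends. We are left with finitely many multiples of $C^1$ graphs over punctured covers. By (C1) their images are embedded. They are pairwise disjoint and relatively closed in a punctured ball, and by (C3) each of them becomes a topological disk when we add the origin. \qed

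\section{The average-free approximation}

From now on $T$ denotes a fixed cluster of multiplicity $Q$ over $\gB:=\gB_k$. Unless stated otherwise, constants and smallness conditions depend only on $n,k,Q,\kappa,g,\omega$. We set
\[
h(x):=\operatorname{diam}\{y:(x,y)\in\spt T\},\qquad \mu(U):=\|T\|(U\times\R^n).
\]

\subsection{The main approximation theorem}

\begin{definition}\label{d:scale}
A \emph{scale function} is a positive function $\sigma$ on $\gB$ with $\Lip(\sigma)\le c_0:=\frac1{100}$ and
\[
\sqrt{|x|\,h(x)}\le\sigma(x)\le|x|^{1+3\kappa}.
\]
With $\beta\in\,]0,\frac18]$ the constant of Proposition \ref{p:gain} below, we associate to $\sigma$ the functions
\[
\delta:=\sigma/|x|,\qquad \eta:=\delta^{\beta/2},\qquad \Lambda:=|x|^{\kappa-1}|\log\delta| .
\]
\end{definition}

By (C3), $|x|^{1+3\kappa}$ is a scale function for small $R$. On a disk $B_{20\sigma(x)}(x)$ each of $\sigma,\delta,\eta,\Lambda$ is comparable to its value at the center.

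\begin{theorem}\label{t:approx}
There are $R_1,C>0$ with the following property. For every scale function $\sigma$ there are, on $\{|x|<R_1\}\subset\gB$, a locally Lipschitz $Q$-valued map $u=\bar u+v$ and a Borel set $\cB$ such that:
\begin{itemize}
\item[(i)] $|Du|\le1$, $|Dv|\le C\eta$ and $|v(x)|\le C\sup_{B_{11\sigma}(x)}h\le C|x|\delta^2$.
\item[(ii)] $T=\bG_u$ over the complement of $\cB$, and the measure $\bb(U):=\mu(U\cap\cB)$ satisfies
\begin{align}
\bb(B_\sigma(x))&\le C\eta\int_{B_{2\sigma}(x)}|Dv|^2,\label{e:bad}\\
\min_i|y-u_i(x)|^2&\le C\,\bb(B_\sigma(x))\qquad\text{for }(x,y)\in\spt T.\label{e:support}
\end{align}
\item[(iii)] There are smooth symmetric matrices $a(x)$ of size $2\times2$, with $\det a=1$, and smooth scalar products $\bn(x)$ on $\R^n$, with
\begin{equation}\label{e:coeff}
|a-I|+|\bn-I|\le C|x|^\kappa,\qquad |Da|+|D\bn|\le C\Lambda,
\end{equation}
for which the following holds. Put
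\begin{align*}
\ba(Dv)&:=\sum_{i,b,c}a^{bc}\,\bn(\partial_bv_i,\partial_cv_i),\\
\cR(v)&:=(\eta+|Dv|)|Dv|^2+\Lambda|v||Dv|+|v|^2\big|\log|v|\big|.
\end{align*}
Let $\Omega\subset\{|x|<r\}$ be open, with $r<R_1$. Let $v'$ be locally Lipschitz, average-free and equal to $v$ outside $\Omega$, with $|v'|\le|x|$ and $|Dv'|\le1$. Then
\begin{equation}\label{e:compare}
\int_\Omega\ba(Dv)\le\int_\Omega\ba(Dv')+C\int_\Omega\big(\cR(v)+\cR(v')\big)+C\,\bb(\Omega).
\end{equation}
\item[(iv)] If $h\equiv0$, then $T=Q\bG_{\bar u}$ and $\bar u$ is $C^1$.
\end{itemize}
\end{theorem}

In \eqref{e:bad} and \eqref{e:compare} the average $\bar u$ contributes no error of its own. This is what allows us to do without a center manifold.

\subsection{The order of a cluster}
Let $v$ be given by Theorem \ref{t:approx} for $\sigma=|x|^{1+3\kappa}$. The \emph{order} of $T$ is
\[
\alpha:=\sup\Big\{m:\ \int e^{2mt}\big(|v|^2+|\nabla v|^2\big)\,dt\,d\theta<\infty\Big\}.
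\]
By Theorem \ref{t:approx}(i) we have $1<\alpha\le\infty$. In view of Theorem \ref{t:approx}(iv), the next two propositions imply Theorem \ref{t:induction}.

\begin{proposition}\label{p:finite}
If $\alpha<\infty$, then alternative (b) of Theorem \ref{t:induction} holds.
\end{proposition}

\begin{proposition}\label{p:infinite}
If $\alpha=\infty$, then $h(x)=0$ for all sufficiently small $|x|$.
\end{proposition}

We prove Theorem \ref{t:approx} in Sections \ref{s:excess} and \ref{s:construction}, and the two propositions in Sections \ref{s:finite} and \ref{s:infinite}.

\section{Estimates on the excess}\label{s:excess}

In this section $\eps$ is a small constant, $B_r=B_r(x)$ with $2r\le|x|\le\eps$, and $P$ is an $n\times2$ matrix with $|P|\le\eps$. Let $T^P$ be the image of $T\res B_r$ under the shear $(x,y)\mapsto(x,y-Px)$. The formula $\be^P(U):=\be(T^P\res U)$ defines a measure. Comparing tangent planes and using (C2), we have
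\begin{equation}\label{e:slopes}
\be^{P'}(U)\le C\be^P(U)+C|P-P'|^2|U|,\qquad |P-P'|^2|U|\le C\big(\be^P(U)+\be^{P'}(U)\big),
\end{equation}
and $|U|\le\mu(U)\le C(|U|+\be^P(U))$. For Lipschitz maps the area formula gives
\begin{equation}\label{e:graph}
(1-C\Lip(u)^2)\Dir(u)\le2\be(\bG_u)\le\Dir(u).
\end{equation}

\subsection{Almost minimality of the excess}

\begin{lemma}\label{l:quasi}
Take the restriction of the current of Assumption \ref{a:main} to a Borel subset of a small ball $\bB_\varrho(0)$, and let $S$ be its shear by $P$. If $S'-S$ is a compactly supported integral cycle, then
\[
\be(S)\le\big(1+C(\varrho+|P|)\big)\be(S')+C\big(\mass(S)+\mass(S')\big)^{3/2}.
\]
\end{lemma}

\begin{proof}
Projecting onto the sheared ball, which is convex, does not increase the mass or the excess of $S'$. So we may assume that $S'$ lies in it. We keep the names $g,\omega$ for the sheared data; $g$ is within $C(\varrho+|P|)$ of the euclidean metric.

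Let $\varpi(\xi):=\langle\xi,\vec\pi_0\rangle_g/|\vec\pi_0|_g$, which is a Lipschitz form. The quantities $|\xi|_g-\varpi(\xi)$ and $|\xi|-\langle\xi,\vec\pi_0\rangle$ agree up to a factor $1\pm C(\varrho+|P|)$. This is clear if $\langle\xi,\vec\pi_0\rangle\le0$. Otherwise it follows from $|\xi|_g^2-\varpi(\xi)^2=\operatorname{dist}_g(\xi,\R\vec\pi_0)^2$. Now write $\cF(S)=(\mass_g(S)-S(\varpi))+S(\varpi-\omega)$ and use \eqref{e:min} and \eqref{e:stokes}.
\end{proof}

\subsection{Lipschitz approximation}
Define
\[
\cB^P_\lambda(B_r):=\{x'\in B_{3r/4}:\ \be^P(B_s(x'))>\lambda s^2\text{ for some }s\le r/4\}.
\]
The following is \cite[Proposition 2.2]{DS3}, which requires no minimality, applied with threshold $100\lambda$.

\begin{proposition}\label{p:lip}
If $\be^P(B_r)\le\lambda r^2$ and $\lambda<\frac1{100}$, there is a $Q$-valued map $u$ on $B_{3r/4}$ with $\Lip(u)\le C\sqrt\lambda$ and $\bG_u=T^P$ over the complement of $\cB^P_\lambda(B_r)$.
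\end{proposition}

Vitali's lemma gives $\mu(\cB^P_\lambda(B_r))\le C\lambda^{-1}\be^P(B_r)$. The average-free part $v$ satisfies $|v|\le\sqrt Q\,h$ a.e.\ outside $\cB^P_\lambda(B_r)$. Truncating $v$ radially, we will always assume that $|v|\le\sqrt Q\sup_{B_r}h$ everywhere.

\begin{proposition}\label{p:gain}
There is $\beta\in\,]0,\frac18]$ such that, if $\be^P(B_r)\le Er^2$, $r\le E$ and $E^\beta\le\lambda\le\eps$, then
\[
\mu\big(\cB^P_\lambda(B_r)\cap B_{r/2}\big)\le C\lambda Er^2 .
\]
\end{proposition}

\begin{proof}
Let $f:=|\vec T^P-\vec\pi_0|$ and $\mathbf t(U):=\int_{U\times\R^n}f\,d\|T^P\|$.

\medskip
{\bf Step 1.} We claim that, for small $\vartheta>0$ and any disk $B_{4s}\subset B_r$ with $\be^P(B_{4s})\le\vartheta^5s^2$,
\begin{equation}\label{e:RH}
\be^P(B_s)\le C\vartheta\,\be^P(B_{4s})+C\vartheta^{-1}s^{-2}\,\mathbf t(B_{4s})^2+Cs^3 .
\end{equation}
Rescale to $s=1$, and put $e:=\be^P(B_4)$ and $\mathbf t:=\mathbf t(B_4)$. Let $u$ be given by Proposition \ref{p:lip} at level $\vartheta^2$. We can choose $\varrho\in\,]1,2[$ such that the slice of $T^P-\bG_u$ over $\partial B_\varrho$ has mass at most $Ce/\vartheta^2$ and
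\[
\int_{\partial B_\varrho}|Du|^2\le Ce,\qquad \int_{\partial B_\varrho}|Du|\le C\mathbf t+Ce/\vartheta .
\]
The slice bounds a current of mass at most $Ce^2/\vartheta^4\le C\vartheta e$.

Decompose $u|_{\partial B_\varrho}$ into curves $\gamma$, with means $\bar\gamma$. Extend each of them inside as $\bar\gamma+\chi\,(\gamma-\bar\gamma)$, where the radial cutoff $\chi$ decreases from $1$ to $0$ in a layer of width $\vartheta$. The resulting map $u'$ satisfies
\[
\Dir(u')\le C\vartheta e+C\vartheta^{-1}(\mathbf t+e/\vartheta)^2\le C\vartheta e+C\vartheta^{-1}\mathbf t^2 .
\]
Scale back and apply Lemma \ref{l:quasi} to the sum of $\bG_{u'}$ and the filling. Both masses are at most $Cs^2$, so \eqref{e:graph} gives \eqref{e:RH}.

\medskip
{\bf Step 2.} Let $E^{1/2}\le\ell\le\eps$ and $x'\in\cB_\ell:=\cB^P_\ell(B_r)$. Let $s$ be the supremum of the radii $s\le r/4$ for which $\be^P(B_s(x'))>\ell s^2$. Then
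\[
s\le rE^{1/4},\qquad \be^P(B_s(x'))\ge\ell s^2,\qquad \be^P(B_{20s}(x'))\le400\,\ell s^2 .
\]
Fix $\vartheta$ small, and then $\eps$. Since $s\le E\ll\ell$, \eqref{e:RH} gives $\mathbf t(B_{4s}(x'))\ge c\sqrt\ell\,s^2$. The sets $\{f^2\le\ell/M\}$ and $\{f^2>M\ell\}$ contribute at most $C\sqrt{\ell/M}\,s^2$ to this integral. Hence, for a large constant $M$, the Cauchy--Schwarz inequality gives
\[
\int_{\bC_{4s}(x')\cap\{\ell/M<f^2\le M\ell\}}f^2\,d\|T^P\|\ge c\,\ell s^2 .
\]
Put $\Phi(\ell,\varrho):=\int_{\bC_\varrho(x)\cap\{f^2>\ell\}}f^2\,d\|T^P\|$. For $\varrho\le5r/8$ and $\varrho':=\varrho+4rE^{1/4}$, Vitali's lemma yields
\begin{equation}\label{e:level}
\ell\,|\cB_\ell\cap B_\varrho|+\be^P(\cB_\ell\cap B_\varrho)\le C\big[\Phi(\ell/M,\varrho')-\Phi(M\ell,\varrho')\big].
\end{equation}
By Proposition \ref{p:lip}, $f^2\le M\ell$ over the complement of $\cB_\ell$ if $M$ is large. So the left hand side is at least $\frac12\Phi(M\ell,\varrho)$, and therefore
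\[
\Phi(M\ell,\varrho)\le\tfrac{2C}{2C+1}\,\Phi(\ell/M,\varrho').
\]
We iterate this between the levels $E^{1/4}$ and $E^{1/2}$. The number of steps is comparable to $|\log E|$, and the radius grows by less than $r/16$ in total. We obtain $\Phi(E^{1/4},9r/16)\le CE^{1+\gamma}r^2$ for some $\gamma>0$. Take $\beta:=\min\{\frac\gamma2,\frac18\}$. Then \eqref{e:level} with $\ell=\lambda$ gives $\mu(\cB_\lambda\cap B_{r/2})\le C\lambda^{-1}E^{1+\gamma}r^2\le C\lambda Er^2$.
\end{proof}

\subsection{Decay or spreading}

\begin{proposition}\label{p:decay}
There are $\vartheta\in\,]0,\frac1{10}[$ and $c>0$ such that, for $\eps$ small enough, the following holds. If $\be^P(B_r)\le Er^2$, $E\le\eps$ and $r\le\eps E$, then
\begin{itemize}
\item[(i)] either $\be^{P'}(B_{\vartheta r})\le\vartheta E\,(\vartheta r)^2$ for some $P'$ with $|P'-P|\le C\sqrt E$;
\item[(ii)] or $\sup_{B_r}h^2\ge cEr^2$, and moreover
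\[
\int_{B_{\vartheta r}}|D\hat v|^2\ge cEr^2
\]
for the average-free part $\hat v$ of any Lipschitz map whose graph agrees with $T$ over $B_{\vartheta r}$, except over a set of measure at most $cEr^2$.
\end{itemize}
\end{proposition}

\begin{proof}
We write $o(1)$ for quantities which tend to $0$ with $\eps$. Let $u=\bar u+v$ be given by Proposition \ref{p:lip} at level $E^\beta$, and let $B:=B_{r/2}$. By Proposition \ref{p:gain}, $\mass((T^P-\bG_u)\res B)=o(1)Er^2$ and $\Dir(u,B)\le CEr^2$.

Let $u'$ be Lipschitz, with $u'=u$ on $\partial B$ and $\Dir(u',B)\le CEr^2$. Lemma \ref{l:quasi}, with the competitor $T^P-\bG_u+\bG_{u'}$, and \eqref{e:graph} give
\[
\Dir(u,B)\le\Dir(u',B)+o(1)Er^2 .
\]
First take $u'=u+\zeta$ with $\zeta\in C_c^\infty(B)$. By density, the harmonic function $w$ with the boundary values of $\bar u$ satisfies $\int_B|D\bar u-Dw|^2=o(1)Er^2$.

Next take $u'=\bar u+(1-\chi^2)v$, where $\chi$ is a cutoff in $B$ equal to $1$ on $B_{r/4}$. By convexity,
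\begin{equation}\label{e:cutoff}
|D((1-\chi^2)v)|^2\le(1-\chi^2)|Dv|^2+4|D\chi|^2|v|^2 .
\end{equation}
(The left hand side may be assumed to have integral at most $CEr^2$, since otherwise $\sup_{B_r}h^2\geq cEr^2$ and the next inequality is trivial.) Hence
\begin{equation}\label{e:cacc}
\int_{B_{r/4}}|Dv|^2\le C\sup_{B_r}h^2+o(1)Er^2 .
\end{equation}
With $P':=P+Dw(x)$, interior estimates for $w$ and \eqref{e:graph} give $|P'-P|\le C\sqrt E$ and
\[
\be^{P'}(B_{\vartheta r})\le\int_{B_{\vartheta r}}|Dv|^2+(C\vartheta^4+o(1))Er^2 .
\]
Fix $\vartheta$ with $(C+2)\vartheta<1$, and then $\eps$. If (i) fails, then $\int_{B_{\vartheta r}}|Dv|^2\ge\vartheta^4Er^2$. The bound on $h$ follows from \eqref{e:cacc}. The bound on $\hat v$ follows because $|Dv|\le1$, and $|Dv|=|D\hat v|$ a.e.\ outside a set of measure $(c+o(1))Er^2$.
\end{proof}

\section{Construction of the approximation}\label{s:construction}

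In this section we prove Theorem \ref{t:approx}. All points $x$ have $|x|$ small, independently of $\sigma$.

\subsection{Stopping radii}
Put $E(x,r):=|x|^{2\kappa-1}r$. By (C3), Proposition \ref{p:decay} applies in $B_{|x|/2}(x)$ with $P=0$ and $E=E(x,|x|/2)$. As long as alternative (i) holds, we can apply it again at the radii $\vartheta^j|x|/2$, and the slopes stay below $C|x|^\kappa$. Let $r(x)$ be the first radius at which (i) fails, and $r(x):=0$ if there is none. We claim that
\begin{equation}\label{e:stop}
r(x)\le\sigma(x)/100 .
\end{equation}
Otherwise, with $r=r(x)$, we would have $\sigma\le Cr$ and $\sigma\le C|x|^{1+3\kappa}$ on $B_r(x)$. On this disk, then,
\[
h^2\le C\sigma^4|x|^{-2}\le C|x|^{3\kappa-1}r^3=C|x|^\kappa E(x,r)\,r^2,
\]
which contradicts alternative (ii).

For every positive $s\in[r(x),|x|/2]$ we thus have a slope $P_{x,s}$ with
\begin{equation}\label{e:campanato}
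\be^{P_{x,s}}(B_s(x))\le CE(x,s)s^2,\qquad |P_{x,s}|\le C|x|^\kappa .
\end{equation}
Summing a geometric series and using \eqref{e:slopes}, we also have
\begin{equation}\label{e:chain}
|P_{x,s}-P_{x',s'}|^2\le CE(x,s)\qquad\text{if }x'\in B_s(x)\text{ and }s'\le s .
\end{equation}
Note that $E(x,\sigma(x))=|x|^{2\kappa}\delta(x)\ll\delta(x)$.

\subsection{Gluing}
Choose points $x_j$, with $\sigma_j:=\sigma(x_j)$, such that the disks $B_{\sigma_j}(x_j)$ cover and the disks $B_{\sigma_j/5}(x_j)$ are disjoint. The disks $B_{8\sigma_j}(x_j)$ have bounded overlap. Let $\chi_j$ be a partition of unity subordinate to the $B_{2\sigma_j}(x_j)$, with $|D\chi_j|\le C/\sigma_j$.

Apply Proposition \ref{p:lip} in $B_{8\sigma_j}(x_j)$, with slope $P_j:=P_{x_j,8\sigma_j}$ and level $\eta(x_j)^2$, and undo the shear. We get maps $u_j=\bar u_j+v_j$ on $B_{6\sigma_j}(x_j)$ and exceptional sets $\cB_j$ with
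\[
|D\bar u_j-P_j|+|Dv_j|\le C\eta,\qquad |\cB_j|\le C\delta^{1-\beta}\sigma_j^2 .
\]
Suppose $x\in\spt\chi_i\cap\spt\chi_j$. Then $u_i=u_j$ at some point of $B_{\sigma_j}(x)$, and $|P_i-P_j|\le C\eta$. Therefore $\cG(u_i(x),u_j(x))\le C\eta\sigma$.

Let $\bar u:=\sum_j\chi_j\bar u_j$, let $v$ be the average-free part of the interpolation of the $v_j$, and put
\[
u:=\bar u+v,\qquad \cB:=\bigcup_j\big(\cB_j\cap B_{2\sigma_j}(x_j)\big).
\]
Then $T=\bG_u$ over the complement of $\cB$, and $|D\bar u-P_j|+|Dv|\le C\eta$ on $B_{2\sigma_j}(x_j)$. This proves (i). It also gives $|\bar u|\le C|x|$.

\subsection{The exceptional set}
Let $x\in\cB$ and $r:=r(x)$. By \eqref{e:slopes}, \eqref{e:campanato} and \eqref{e:chain}, if $x\in B_{3\sigma_j}(x_j)$ then
\begin{equation}\label{e:large}
\be^{P_j}(B_s(x))\le C\delta s^2\qquad\text{for }r\le s\le8\sigma_j .
\end{equation}
Since $\delta\ll\eta^2$, it follows that $r>0$.

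Now let $x'\in\cB\cap B_{r/2}(x)$, say $x'\in\cB_j\cap B_{2\sigma_j}(x_j)$. Then $\be^{P_j}(B_s(x'))>\eta(x_j)^2s^2$ for some $s\le2\sigma_j$. If $s\ge r/4$, then $B_s(x')\subset B_{4s}(x)$, which contradicts \eqref{e:large}. So $s<r/4$, and by \eqref{e:slopes} and \eqref{e:chain} the point $x'$ belongs to $\cB^{P_{x,r}}_{c\eta^2}(B_r(x))$. Since $E(x,r)^\beta\ll\eta^2$, Proposition \ref{p:gain} gives
\begin{equation}\label{e:local}
\bb(B_{r/2}(x))\le C\eta^2E(x,r)\,r^2 .
\end{equation}
In particular $u$ is admissible in Proposition \ref{p:decay}(ii), and so
\[
\bb(B_{r/2}(x))\le C\eta^2\int_{B_{r/10}(x)}|Dv|^2 .
\]
Vitali's lemma and \eqref{e:stop} now give \eqref{e:bad}. The same covering argument applied to \eqref{e:local}, together with \eqref{e:campanato} and \eqref{e:chain}, gives
\begin{equation}\label{e:growth}
\bb(B_s(x))+\int_{B_s(x)}|Du-P_{x,\sigma(x)}|^2\le C|x|^{2\kappa-1}s^3\qquad\text{for }\sigma(x)\le s\le|x|/4 .
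\end{equation}

Let $\varrho$ be the distance of $(x,y)\in\spt T$ from the graph of $u$. By \eqref{e:density} and \eqref{e:bad},
\[
c\min\{\varrho,\sigma\}^2\le\bb(B_\sigma(x))\le C\eta\sigma^2 .
\]
Since $|Du|\le1$, this proves \eqref{e:support}.

If $h\equiv0$, then $v=0$ by (i) and $\bb=0$ by \eqref{e:bad}, so $T=Q\bG_{\bar u}$. Moreover $r(x)=0$ for every $x$. Thus \eqref{e:campanato} holds at all scales, and $\bar u\in C^{1,1/2}_{\rm loc}$ by Campanato's criterion. This proves (iv).

\subsection{The slope of the average}
Write $\cF(\bG_u)=\int\sum_iL(x,u_i,Du_i)\,dx$. The integrand $L(x,y,\Xi)$ is smooth in $\Xi$. It is Lipschitz in $(x,y)$, and so are its derivatives in $\Xi$. Its Hessian at a slope $P$ has the form
\begin{equation}\label{e:hessian}
L_{\Xi\Xi}(x,y,P)[\Xi,\Xi]=\sum_{b,c}a^{bc}\,\bn(\Xi_b,\Xi_c)+\bw(\Xi_1,\Xi_2),\qquad\bw\text{ skew}.
\end{equation}
Here $a=\sqrt{\det g_P}\,g_P^{-1}$, where $g_P$ is the metric induced on the graph of $P$, and $\bn$ is the scalar product of the components $g$-normal to this graph.

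To see \eqref{e:hessian}, split the vertical vectors $\Xi_b$ into normal and tangential parts, and let $F$ be the $2\times2$ matrix of the latter. The area element is
\[
\sqrt{\det g_P}\,\Big(\det(I+F)+\tfrac12\sum g_P^{bc}\,\bn(\Xi_b,\Xi_c)\Big)+O(|\Xi|^3).
\]
Both $\det F$ and the quadratic part of the $\omega$-term are skew in $(\Xi_1,\Xi_2)$. Note that $a,\bn,\bw$ are smooth functions of $(g,\omega,P)$, and that $a=I$, $\bn=I$ when $g$ is euclidean and $P=0$.

Fix a mollifier $\phi\in C_c^\infty(B_1)$ and set
\[
P(x):=\int D\bar u(x+\sigma(x)z)\,\phi(z)\,dz .
\]
Then $|D\bar u-P|\le C\eta$, and $|P|\le C|x|^\kappa$ by \eqref{e:growth}.

\begin{lemma}\label{l:slope}
$|DP|\le C\Lambda$.
\end{lemma}

\begin{proof}
Fix $x_0$ and let $\sigma:=\sigma(x_0)$. For $\psi\in C_c^\infty(B_1)$ put $\psi_\sigma(x):=\sigma^{-2}\psi((x-x_0)/\sigma)$. Differentiating the definition of $P$, we see that it is enough to bound the distributional pairing of $D^2\bar u$ with $\psi_\sigma$ by $C_\psi\Lambda(x_0)$.

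Let $\zeta\in C_c^\infty(B_{|x_0|/4}(x_0),\R^n)$. Compare $T$ with its images under $(x,y)\mapsto(x,y\pm s\zeta(x))$ and let $s\downarrow0$. Since $g$ and $\omega$ are Lipschitz, \eqref{e:min} gives
\[
\Big|\int\sum_iL_\Xi(x,u_i,Du_i):D\zeta\Big|\le C\int|\zeta|\,d\mu+C\int|D\zeta|\,d\bb .
\]
Expand $L_\Xi$ around $(x_0,\bar u(x_0),P_0)$, where $P_0:=P_{x_0,\sigma}$. The constant term and the skew term integrate to zero. With $\varrho(x):=\sigma+|x-x_0|$ and the frozen coefficients $a,\bn$, we get
\begin{equation}\label{e:frozen}
\Big|\int\sum_{b,c} a^{bc}\,\bn(\partial_b\bar u,\partial_c\zeta)\Big|\le C\int|\zeta|\,d\mu+C\int|D\zeta|\,d\bb+C\int|D\zeta|\big(\varrho+|Du-P_0|^2\big).
\end{equation}

Let $\Gamma$ be the fundamental solution of $\sum a^{bc}\partial_b\partial_c$. Let $\chi$ be a cutoff in $B_{|x_0|/4}(x_0)$ equal to $1$ on the disk of half the radius. For a unit vector $e$ take $\zeta:=\chi\,\partial_i\partial_j(\Gamma*\psi_\sigma)\,e$, so that $|D^l\zeta|\le C\varrho^{-2-l}$.

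By \eqref{e:growth}, each dyadic range of $\varrho$ contributes at most $C|x_0|^{2\kappa-1}$ to the right hand side of \eqref{e:frozen}. There are at most $C|\log\delta(x_0)|$ such ranges. On the left hand side we subtract from $\bar u$ an affine map of slope $P_0$ and integrate by parts. We obtain the pairing of $\bn(\partial_i\partial_j\bar u,e)$ with $\psi_\sigma$, plus terms containing derivatives of $\chi$. By \eqref{e:growth} and the Poincar\'e inequality these are $O(|x_0|^{\kappa-1})$.
\end{proof}

\subsection{Proof of \eqref{e:compare}}
Evaluate $g$ and $\omega$ at $(x,\bar u(x))$. Regularize these two functions of $x$, and $P(x)$, changing them by less than $\min\{\eta,|x|^\kappa\}$. Let $a,\bn,\bw$ be the resulting coefficients in \eqref{e:hessian}. By Lemma \ref{l:slope} they satisfy \eqref{e:coeff} and $|D\bw|\le C\Lambda$. The form
\[
\bL(Dv):=\ba(Dv)+\sum_i\bw(\partial_1v_i,\partial_2v_i)
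\]
differs from $\sum_iL_{\Xi\Xi}(x,\bar u,D\bar u)[Dv_i,Dv_i]$ by $O(\eta|Dv|^2)$. We first prove \eqref{e:compare} with $\bL$ in place of $\ba$.

\medskip
{\it Case (a).} Put $u':=\bar u+v'$. Then
\[
\cF(\bG_u\res\Omega)\le\cF(\bG_{u'}\res\Omega)+C\bb(\Omega).
\]
If $v'=v$ near the origin, this is \eqref{e:min} for the competitor $T-\bG_u+\bG_{u'}$. In general, interpolate between $v$ and $v'$ on $\{\varrho<|x|<2\varrho\}$. This costs $O(\varrho^2)$, and we let $\varrho\downarrow0$.

Now expand in $Dv_i$, and then in $v_i$. The linear terms cancel because $\sum_iv_i=0$ and $\sum_iDv_i=0$. Since $L_y$ is log-Lipschitz and $L_\Xi$ is Lipschitz,
\[
\sum_iL(x,\bar u+v_i,D\bar u+Dv_i)=QL(x,\bar u,D\bar u)+\tfrac12\bL(Dv)+O(\cR(v)).
\]
The same holds for $v'$ with the same first term, and the claim follows.

\medskip
{\it Case (b).} Here $L\ge0$, and $L(x,u_i,Du_i)=0$ for a.e.\ $x\notin\cB$. At such points $L_\Xi(x,u_i,Du_i)=0$ and $L_{\Xi\Xi}(x,u_i,Du_i)\ge0$. Expanding around $(x,\bar u,D\bar u)$ and using $\sum_iDv_i=0$,
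\[
0=\sum_iL_\Xi(x,u_i,Du_i):Dv_i=\bL(Dv)+O(\cR(v)).
\]
Hence $\int_\Omega\bL(Dv)\le C\int_\Omega\cR(v)+C\bb(\Omega)$.

By \eqref{e:bad}, every $x$ is within distance $\sigma(x)$ of one of the points just considered. The position and the slope of a sheet at that point are within $C\eta$ of $(x,\bar u(x))$ and $P(x)$. Therefore $\bL(Dv')\ge-C\eta|Dv'|^2$ everywhere, and the claim follows again.

\medskip
It remains to remove the skew part. The current $\bG_v-\bG_{v'}$ is a cycle. Test it with the differential of the $1$-form $\bw(y,dy)$, cut off near the origin. The cutoff error tends to zero because $|v|+|v'|\le C|x|$. We find that the integrals of the skew parts for $v$ and $v'$ differ by at most $C\int_\Omega\Lambda(|v||Dv|+|v'||Dv'|)$. This proves \eqref{e:compare} and Theorem \ref{t:approx}. \qed

\section{Clusters of finite order}\label{s:finite}

In this section we prove Proposition \ref{p:finite}. Here $\sigma=|x|^{1+3\kappa}$ and constants may depend on $T$. Integrals are taken in the cylindrical coordinates, and $s$ denotes the running value of $t$. We set
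\[
H(t):=\int|v(t,\cdot)|^2d\theta,\qquad G(t):=\int|\partial_\theta v(t,\cdot)|^2d\theta,\qquad \bD(t):=\int_{\{s>t\}}|\nabla v|^2 .
\]
Fix $0<\nu<\min\{\kappa\beta,\alpha-1\}$. Then $|v|+|\nabla v|\le Ce^{-(1+\nu)s}$. By \eqref{e:bad} and the definition of $\alpha$,
\begin{equation}\label{e:small}
\bb(\{s>t\})+\int_{\{s>t\}}e^{-\nu s}(|v|^2+|\nabla v|^2)\le Ce^{-(2\alpha+\nu/2)t}.
\end{equation}
We will use the elementary inequality
\begin{equation}\label{e:log}
z^2|\log z|\le\ell z^2+e^{-2\ell}\qquad(0<z\le1,\ \ell\ge0).
\end{equation}
Let $t$ be large, and let $v'$ equal $v$ outside $\Omega\subset\{s>t\}$ and satisfy $|v'|+|\nabla v'|\le Ce^{-(1+\nu)s}$. Then \eqref{e:coeff}, \eqref{e:compare}, \eqref{e:small} and \eqref{e:log} with $\ell=\alpha s$ give
\begin{equation}\label{e:flat}
\int_\Omega|\nabla v|^2\le\int_\Omega|\nabla v'|^2+Ce^{-\nu t}\int_\Omega(|v'|^2+|\nabla v'|^2)+Ce^{-(2\alpha+\nu/2)t}.
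\end{equation}
Here $v'$ need not be average-free, since subtracting its average lowers the right hand side.

\subsection{An epiperimetric inequality}
Decompose $v(t,\cdot)$ into curves and expand each of them in a Fourier series. All frequencies $m$ belong to $(kQ!)^{-1}\N$. Let $H_m$ be the total squared $L^2$ norm of the modes of frequency $m$, so that $H=\sum H_m$ and $G=\sum m^2H_m$. Put
\[
Z:=\sum_m|m^2-\alpha^2|H_m\ \ge\ |G-\alpha^2H| .
\]

Fix a nonzero $\chi\in C_c^\infty(]0,1[)$ with $\chi\ge0$, and a small $c_1>0$. Define $v'$ at time $t+s$ by multiplying each mode of frequency $m$ by $e^{-\alpha s}(1+\psi_m(s))$, where $\psi_m:=c_1\operatorname{sign}(\alpha-m)\chi$. Only finitely many frequencies are at most $\alpha$, so $v'$ is Lipschitz and admissible in \eqref{e:flat}. Integrating by parts,
\[
\int_{\{s>t\}}|\nabla v'|^2=\sum_mH_m\Big(\alpha+\int_0^\infty e^{-2\alpha s}\big[(\psi_m')^2+(m^2-\alpha^2)(1+\psi_m)^2\big]ds\Big).
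\]
The numbers $|m^2-\alpha^2|$ with $m\ne\alpha$ are bounded away from zero. Hence, for small $c_1$, the terms linear in $\psi_m$ dominate the quadratic ones, and \eqref{e:flat} gives
\begin{equation}\label{e:epi}
2\alpha(\bD-\alpha H)\le G-\alpha^2H-cZ+{\rm Err},
\end{equation}
where ${\rm Err}:=Ce^{-\nu t}(G+H)+Ce^{-(2\alpha+\nu/2)t}$. Note that $\int^\infty e^{(2\alpha+\nu/4)t}\,{\rm Err}\,dt<\infty$. We may enlarge $Z$ until equality holds in \eqref{e:epi}, which makes it measurable in $t$.

\subsection{Convergence to a homogeneous map}
Let
\[
\bW:=e^{2\alpha t}(\bD-\alpha H),\qquad Y:=\int|\partial_tv+\alpha v|^2d\theta .
\]
A direct computation gives $\bW'=2\alpha\bW-e^{2\alpha t}(G-\alpha^2H+Y)$. By \eqref{e:epi} and $Z\ge|G-\alpha^2H|$, there is $\eps_0\in\,]0,\nu/4]$ such that
\[
(e^{\eps t}\bW)'+e^{(2\alpha+\eps)t}\big(Y+\tfrac c2Z\big)\le2e^{(2\alpha+\eps)t}\,{\rm Err}\qquad\text{for }|\eps|\le\eps_0 .
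\]
By the definition of $\alpha$, $e^{-\eps_0t}\bW\to0$ along a sequence of times. Taking $\eps=-\eps_0$ and integrating up to infinity, we get $\bW\ge-Ce^{-\eps_0t}$. Taking $\eps=\eps_0$, we then get
\begin{equation}\label{e:rate}
|\bW|\le Ce^{-\eps_0t},\qquad\int^\infty e^{(2\alpha+\eps_0)t}(Y+Z)\,dt<\infty .
\end{equation}

The bound on $Y$ shows that $\tilde v:=e^{\alpha t}v(t,\cdot)$ converges in $L^2(d\theta)$ to an average-free map $f$, at the rate $e^{-\eps_0t/2}$. Hence $\bD+H\le Ce^{-2\alpha t}$. If $f$ were zero, we would have $\bD+H\le Ce^{-(2\alpha+\eps_0)t}$, contradicting the definition of $\alpha$. So $f\ne0$.

The convergence is uniform. Indeed, the modes of $\partial_\theta\tilde v$ of frequency $\alpha$ are bounded, and the others have squared $L^2$ norm at most $Ce^{2\alpha t}Z$. By \eqref{e:rate} and the Lipschitz bound, on a disk of radius $\varrho\le1$ centered at time $t$ we have
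\[
\int|\nabla\tilde v|^2\le C\varrho^2+C\min\{e^{-\eps_0t},\varrho^2e^{2\alpha t}\}\le C\varrho^{2\gamma},\qquad\gamma:=\frac{\eps_0}{2\alpha+\eps_0}.
\]
Morrey's lemma, applied to $\bm\xi\circ\tilde v$, gives a uniform H\"older bound.

\subsection{The limit is Dir-minimizing}
The maps $v_j(s,\theta):=e^{\alpha j}v(j+s,\theta)$ have locally bounded energy and converge locally uniformly to $w:=e^{-\alpha s}f(\theta)$. Let $U$ be a small disk of the cylinder, and let $w'\in W^{1,2}$ equal $w$ near $\partial U$.

Take $N$ disjoint concentric annuli close to $\partial U$, in which $w'=w$. Along a subsequence, $v_j$ has energy at most $C/N$ in one of them, and so does $w$. Approximate $w'$ in $W^{1,2}$ by a Lipschitz map $w''$ \cite[Proposition 2.5]{DS1}, and interpolate across this annulus between $w''$ inside and $v_j$ outside. After scaling back, and for large $j$, the result is admissible in \eqref{e:flat}. Its energy in the annulus is at most
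\[
C/N+C\Dir(w'',\text{annulus})+C_N\|\cG(v_j,w'')\|^2_{L^2(\text{annulus})} .
\]
Let $j\to\infty$, then $w''\to w'$, and finally $N\to\infty$. By lower semicontinuity, $\Dir(w,U)\le\Dir(w',U)$.

By Almgren's theorem \cite[Theorem 0.11]{DS1}, outside a countable set a planar Dir-minimizer is locally a sum of smooth sheets, any two of which are equal or disjoint. The singular set of $w$ is invariant under translations in $s$, so it is empty. Therefore $f$ consists of smooth curves $f_j:\R/2\pi kl_j\Z\to\R^n$ with multiplicities $Q_j$, and over each $\theta\in\R/2\pi k\Z$ their $\sum_jl_j$ values are distinct. Since $f$ is average-free and nonzero, $\sum_jl_j\ge2$. Hence $Q_j<Q$ for all $j$.

\subsection{Splitting}
Let $4d_0>0$ be the least distance between distinct values of $f$ over a point. Consider the tubes
\[
\big\{(x,y)\in\gB_{kl_j}\times\R^n:\ \big|y-\bar u(x)-|x|^\alpha f_j(\theta)\big|\le d_0|x|^\alpha\big\}.
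\]
They project injectively onto disjoint closed subsets of $\gB_k\times\R^n$. By \eqref{e:support}, \eqref{e:small} and the uniform convergence of $\tilde v$, the interiors of these sets cover $\spt T$ when $R$ is small.

The part of $T$ in each tube is thus a cycle, which we lift to $\gB_{kl_j}\times\R^n$. The lift inherits (C1) and (C3). By the constancy theorem it satisfies (C2) for some integer, and looking at the points outside $\cB$ we see that this integer is $Q_j$. This proves Proposition \ref{p:finite}. \qed

\section{Clusters of infinite order}\label{s:infinite}

In this section we prove Proposition \ref{p:infinite}. For any scale function,
\begin{equation}\label{e:crude}
h(x)^4\le C\int_{B_{2\sigma}(x)}\big(|v|^2+|Dv|^2\big)\,dx .
\end{equation}
Indeed, $h(x)\le2|v(x)|+C\bb(B_\sigma(x))^{1/2}$ by \eqref{e:support}. The second term is estimated by \eqref{e:bad}. For the first, note that $|v|\ge|v(x)|/2$ on the disk of radius $|v(x)|/2\le\sigma$ centered at $x$. In particular, $\alpha=\infty$ implies that $h$ vanishes to infinite order at the origin.

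\subsection{The iteration}
Define
\[
\sigma_*(x):=\sup_{x'\in\gB}\Big(\sqrt{|x'|h(x')}-c_0\,d(x,x')\Big),\qquad \sigma_\tau(x):=|x|\,(|x|/\tau)^N,\quad N:=6/\beta .
\]
For small $R$, only points with $d(x,x')\le|x'|/4$ give positive terms in the supremum. Hence $\sigma_*$ vanishes to infinite order as well, and $\max\{\sigma_*,\sigma_\tau\}$ is a scale function for every $\tau\ge1$.

\begin{proposition}\label{p:step}
There is $t_*$ with the following property. If $t_0\ge t_*$, $\tau\ge t_0^3$ and $\sigma_*\le\sigma_\tau$ on $\{t\ge t_0\}$, then $\sigma_*\le\sigma_{2\tau}$ on $\{t\ge t_0+2\tau^{-1/2}\}$.
\end{proposition}

This implies Proposition \ref{p:infinite}. Indeed, for large $t_0$ the hypothesis holds with $\tau=t_0^4$, because $\sigma_*\le|x|^{2N+1}$ and $|x|\le t_0^{-4}$ on $\{t\ge t_0\}$. We iterate with $\tau_j=2^jt_0^4$. Since $\sum_j2\tau_j^{-1/2}\le1$, we find that $\sigma_*$, and hence $h$, vanishes on $\{t\ge t_0+1\}$.

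\subsection{Setting for the proof of Proposition \ref{p:step}}
Apply Theorem \ref{t:approx} with $\sigma=\max\{\sigma_*,\sigma_\tau\}$. Constants will not depend on $\tau$ or $t_0$. For $t\ge t_0$ set
\[
\rho(t):=e^{-\kappa t/2}\log\tau,\qquad q(t):=\tau^{2-1/t},\qquad\varphi(t):=\int_{t_0}^tq .
\]
Then $\tau\le q\le\tau^2$ and $q'=t^{-2}q\log\tau$. If $t_*$ is large, $\rho/q$ is as small as we wish, and on $\{t\ge t_0\}$ we have
\begin{equation}\label{e:sizes}
q\,\delta\le\eta=(e^{-t}/\tau)^3\le\rho/q,\qquad |x|\Lambda\le C\rho,\qquad e^{-2t}\varphi\le\rho q .
\end{equation}
Since $\det a=1$, the energy takes the form
\[
\ba(Dv)\,dx=\big(A|Xv|_\bn^2+A^{-1}|\partial_\theta v|_\bn^2\big)\,dt\,d\theta,\qquad X=\partial_t+b\,\partial_\theta .
\]
By \eqref{e:coeff}, $(A,b,\bn)$ is close to $(1,0,I)$ and $|\nabla A|+|\nabla b|+|\nabla\bn|\le C\rho$. We now define
\[
H:=\int A|v|^2_\bn\,d\theta,\qquad K:=\int A|Xv|^2_\bn\,d\theta,\qquad G:=\int A^{-1}|\partial_\theta v|^2_\bn\,d\theta,
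\]
and $\bD(t):=\int_t^\infty(K+G)$.

Both $H$ and $\bD$ decay faster than any exponential. For $H$ this follows from Theorem \ref{t:approx}(i). For $\bD$, use \eqref{e:compare} with $v'=(1-\chi^2)v$, where $\chi$ increases from $0$ to $1$ on $[t-1,t]$. Arguing as in \eqref{e:cutoff} and using \eqref{e:bad}, we get
\[
\bD(t)\le o(1)\,\bD(t-2)+O(e^{-mt})\qquad\text{as }t\to\infty,\text{ for every }m .
\]
Iterating this gives the claim. As $q$ is bounded, all the weighted integrals below are finite.

\subsection{The competitor}
Fix $t\ge t_0$ and let $m:=q(t)+M\rho(t)$. The large constant $M$ will be chosen before $t_*$, so we may assume $m\le2q(t)$. Until $M$ is fixed, $C$ does not depend on it.

Let $v'=v$ for $s\le t$, and let $v'$ solve $Xv'=-mv'$ for $s>t$. In other words, we transport $v(t,\cdot)$ along the flow of $X$ and multiply it by $e^{-m(s-t)}$. This map is average-free, and $X\partial_\theta v'=-(m+\partial_\theta b)\,\partial_\theta v'$. By Theorem \ref{t:approx}(i) and \eqref{e:sizes}, it satisfies $|v'|\le|x|$ and $|Dv'|\le C\eta$.

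The quantities $H$ and $G$ computed for $v'$ decay at least like $e^{-(2m-C\rho(t))(s-t)}$. Hence
\[
\int_{\{s>t\}}\ba(Dv')\,dx\le\frac{G+m^2H}{2m-C\rho}\,(t).
\]
By \eqref{e:sizes} and \eqref{e:log} with $\ell=\varphi$, for $w=v$ and $w=v'$ we have
\[
\cR(w)\,dx\le C\Big(\frac\rho q|\nabla w|^2+\rho q|w|^2+e^{-2s-2\varphi}\Big)\,ds\,d\theta .
\]
The function $\rho/q$ decreases, and $(\rho q)(s)\le(\rho q)(t)\,\tau^{s-t}$. So for $w=v'$ the first two terms integrate to at most $C\rho q^{-2}(G+q^2H)$, evaluated at $t$. We insert these bounds in \eqref{e:compare} and multiply by $2q(t)$. For $M$ large we obtain, for a.e.\ $t\ge t_0$,
\begin{equation}\label{e:weiss}
2q\bD\le\Big(1-\frac{M\rho}{4q}\Big)G+(q^2+4M\rho q)H+Cq\Big(\int_t^\infty\mathcal E\,ds+\bb(\{s>t\})\Big),
\end{equation}
where
\[
\mathcal E:=\frac\rho q(K+G)+\rho qH+e^{-2s-2\varphi}.
\]

\subsection{The Carleman estimate}
Multiply \eqref{e:weiss} by $e^{2\varphi}$ and integrate over $[t_0,\infty[$. By Fubini's theorem the left hand side becomes $\int e^{2\varphi}(K+G)-\bD(t_0)$, and $\bD(t_0)\le C$. The last term is at most
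\[
C\int e^{2\varphi}\mathcal E+C\int_{\{t>t_0\}}e^{2\varphi}\,d\bb .
\]
Since $q\delta\le1$, the function $\varphi$ (extended by zero for $t<t_0$) oscillates by at most $C$ on the disks $B_{2\sigma}(x)$ centered in $\{t>t_0\}$. Thus \eqref{e:bad} and \eqref{e:sizes} give
\[
\int_{\{t>t_0\}}e^{2\varphi}\,d\bb\le C+C\int e^{2\varphi}\frac\rho q(K+G),
\]
where the first constant accounts for the parts of these disks lying in $\{t<t_0\}$. We now fix $M$ so large that the errors containing $G$ are absorbed, and arrive at
\begin{equation}\label{e:almost}
\int e^{2\varphi}\Big(K-q^2H+\frac\rho qG\Big)\le C+C\int e^{2\varphi}\Big(\frac\rho qK+\rho qH\Big).
\end{equation}

Let $Y:=\int A|Xv+qv|_\bn^2\,d\theta$. Since $H'=2\int A\sum_i\bn(v_i,Xv_i)\,d\theta+O(\rho H)$, we have
\[
K-q^2H=Y-qH'-2q^2H+O(\rho qH).
\]
We integrate by parts. The boundary term $q(t_0)H(t_0)$ is nonnegative, so
\[
\int e^{2\varphi}(K-q^2H)\ge\int e^{2\varphi}(Y+q'H-C\rho qH).
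\]
Moreover $K\le2Y+2q^2H$, and $\rho/q$ is small. Hence \eqref{e:almost} gives
\[
\int e^{2\varphi}\Big(\frac12Y+(q'-C\rho q)H+\frac\rho qG\Big)\le C .
\]
Now $q'/(\rho q)=t^{-2}e^{\kappa t/2}$, which exceeds $C+1$ if $t_*$ is large. We conclude that
\begin{equation}\label{e:carleman}
\int_{t_0}^\infty e^{2\varphi}\,\frac\rho q\,(K+G+q^2H)\,dt\le C .
\end{equation}

\subsection{Conclusion}
Let $t_1:=t_0+\tau^{-1/2}$. By \eqref{e:crude} and \eqref{e:carleman},
\[
h^4\le C\tau^2e^{t}e^{-2\tau(t-t_0)}\qquad\text{on }\{t\ge t_1\}.
\]
On this set $\tau(t-t_0)\ge\frac12\tau^{1/2}+\frac12\tau(t-t_0)$. Since $\tau\ge t_0^3$, this exceeds any fixed multiple of $t+\log\tau$ when $t_*$ is large. Therefore $\sqrt{|x|h}\le\sigma_{4\tau}$ on $\{t\ge t_1\}$.

Let $x\in\{t\ge t_0+2\tau^{-1/2}\}$, and let $x'$ give a positive term in the definition of $\sigma_*(x)$. Then $|x'|\le\frac43|x|$. If $x'\in\{t\ge t_1\}$, the term is at most $\sigma_{4\tau}(x')\le\sigma_{2\tau}(x)$. Otherwise the segment from $x$ to $x'$ contains a point $x''\in\{t=t_1\}$, and the term is at most
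\[
\sigma_*(x'')-c_0\,d(x,x'')\le|x''|\big(\tau^{-N}-\tfrac12c_0\tau^{-1/2}\big)<0,
\]
a contradiction. This proves Proposition \ref{p:step}. \qed

\section{Proof of Theorem \ref{t:sharp}}

Let $\frac12<s<1$ and $\varrho(y):=(1+|y|^{2s})^{1/2}$. In $\R^3$, with coordinates $(x_1,x_2,y)$, consider
\[
g:=\varrho^2(dx_1^2+dy^2)+dx_2^2,\qquad\omega:=(dx_1+|y|^s\,dy)\wedge dx_2 .
\]
The metric is of class $C^{1,2s-1}$. The form is continuous, closed in the sense of distributions, and has $g$-comass $1$. It calibrates the graph of every solution $y(x_1)$ of $y'=|y|^s$.

Let $T$ be the sum of the graphs of $0$ and of $((1-s)x_1)_+^{1/(1-s)}$ over a small disk centered at the origin. Then $T$ minimizes area for $g$, and $\Sing(T)$ is a segment of the $x_2$-axis. Near the origin, $g$ is induced by the $C^{1,2s-1}$ embedding
\[
(x_1,x_2,y)\mapsto\Big(\varrho(y)\cos x_1,\ \varrho(y)\sin x_1,\ \int_0^y\sqrt{\varrho^2-(\varrho')^2},\ x_2\Big)\in\R^4 .
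\]
Finally, the $C^{0,s}$ form $\omega/\varrho$ semicalibrates $T$ in the euclidean metric. It remains to choose $s$ with $2s-1\ge\gamma$. \qed

\appendix

\section{Proof of Lemma \ref{l:coordinates}}\label{a:coordinates}

The argument is standard. Write $\Sigma$ locally as a graph and mollify the graphing function. The induced metrics are uniformly Lipschitz and converge uniformly. By the Gauss equation their curvatures are uniformly bounded. Solving a Dirichlet problem in a fixed small ball, we obtain harmonic coordinates which are $C^1$-close to the original ones and locally bounded in $W^{2,p}$ for every $p<\infty$.

In these coordinates the metrics are bounded in $W^{1,p}$ and satisfy \cite{DK}
\[
\sum_{i,j}g^{ij}\partial_i\partial_jg_{kl}=-2\,{\rm Ric}_{kl}+O(|Dg|^2).
\]
Hence they are locally bounded in $W^{2,p}$, and the right hand side is locally bounded. Freezing the coefficients at a point $z_0$, we get
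\[
\Big|\sum_{i,j}g^{ij}(z_0)\partial_i\partial_jg(z)\Big|\le C+C|z-z_0||D^2g(z)| .
\]
Take $p>\dim\Sigma$ and represent $g$ by a Newtonian potential, up to a solution of the homogeneous frozen equation. The first term on the right contributes $C|z-z_0|\big|\log|z-z_0|\big|$ to $|Dg(z)-Dg(z_0)|$. By H\"older's inequality, the second contributes $C|z-z_0|$. These bounds are uniform and pass to the limit. \qed

\begin{remark}\label{r:C2}
In case (a), Schauder theory shows that the regular part of $T$ is $C^2$ in these coordinates. The parametrization $F$ of $\Sigma$ satisfies $\partial_i\partial_jF=\sum_k\Gamma_{ij}^k\partial_kF+A_\Sigma(\partial_iF,\partial_jF)$. If $\Sigma$ is $C^2$, it follows that $F$ is $C^2$. In that case our singular set agrees with the one of \cite{DSS3}, which is defined by means of $C^2$ surfaces.
\end{remark}

\section{Proof of Lemma \ref{l:first}}\label{a:first}

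We use two published results.

\smallskip
\noindent\emph{K\"all\'en's theorem} \cite{Ka}. A metric of class $C^s$, $0<s\le2$, on a compact smooth manifold is induced by a $C^{1,\gamma}$ embedding in a euclidean space, for every $\gamma<s/2$.

\smallskip
\noindent\emph{Uniqueness of tangent cones} \cite[Theorem 3.1]{DSS1}. Let a $2$-dimensional integral current in a euclidean space satisfy
\begin{equation}\label{e:almostmin}
\|T\|(\bB_r(z))\le\|T+\partial R\|(\bB_r(z))+Cr^{2+\gamma}
\end{equation}
for all small balls away from its boundary and all integral $R$ supported in them. Then near an interior point $z$ of its support, $T$ is a finite sum of cycles $T^j$ whose supports meet only at $z$. The unique tangent cone of $T^j$ is a multiple $Q_j\cur{\pi_j}$ of a plane, and these planes meet only at the origin. Moreover $\spt T\cap\bB_r(z)$ is within $Cr^{1+\gamma'}$ of $z+\bigcup_j\pi_j$, for some $\gamma'>0$.

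\smallskip
Extend $g$ from a neighborhood of $0$ to a compact manifold, and embed the latter by K\"all\'en's theorem. A ball of radius $r$ centered on the image retracts into the image with Lipschitz constant $1+Cr^\gamma$. By \eqref{e:min} and \eqref{e:stokes}, the mass of the embedded current in such a ball is at most $1+Cr^\gamma$ times that of any competitor. Comparison with cones shows that $e^{Cr^\gamma}r^{-2}\|T\|(\bB_r(z))$ is nondecreasing. Hence $\|T\|(\bB_r(z))\le Cr^2$ locally uniformly, and \eqref{e:almostmin} follows.

Apply the second result and return to the original chart. After an orthogonal change of coordinates, each $T^j$ has tangent cone $Q_j\cur{\pi_0}$ with $Q_j\ge1$, and is supported in $\{|y|\le C|x|^{1+\gamma''}\}$ for some $\gamma''\in\,]0,1[$. Property (C1) is clear, and (C2) follows from the constancy theorem.

For small $r$, choose $\varrho\in\,]2r,4r[$ such that the slice of $T^j$ over $\partial B_\varrho$ has mass at most $Cr$. Join this slice vertically to $Q_j\cur{\partial B_\varrho}$ by a current of mass at most $Cr^{2+\gamma''}$, and add the flat disk $Q_j\cur{B_\varrho}$. Lemma \ref{l:quasi}, with this competitor and $P=0$, gives $\be(T^j\res B_{2r})\le Cr^{2+\gamma''}$. Thus (C3) holds for any $\kappa<\gamma''/7$, once $R$ is small. \qed

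\end{document}
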